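\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Few sums, many values]{Few sums, many values: near-quadratic expansion of all non-degenerate polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\C[x,y]$ not be a polynomial in a single linear form. We prove that every finite $A\subset\C$ with $|A+A|\le K|A|$, $K\ge3$, satisfies $|f(A,A)|\ge \exp(-C(\log K)^C)|A|^{2-\eps}$, where $C$ depends only on $\eps$ and $\deg f$. The exponent $2$ is best possible. Along the way we extend the Bombieri--Pila bound, and a dimension growth bound, from intervals to arbitrary sets with small sumset. The proof uses the recently established zero-free half-plane for Dedekind zeta functions.
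\end{abstract}

\maketitle

\section{Introduction}

Erd\H os and Szemer\'edi \cite{ES} showed that a finite set of integers cannot have both few sums and few products. The conjecture that one of $A+A$ and $A\cdot A$ has size $|A|^{2-o(1)}$ is now known to fail over the reals \cite{BSSZ}. Its conclusion does hold when the sumset is very small: Elekes and Ruzsa \cite{ER} proved that if $A\subset\R$ and $|A+A|\le K|A|$, then $|A\cdot A|\gtrsim K^{-4}|A|^2/\log|A|$. Vu \cite{Vu} asked which polynomials can take the place of $xy$ in such statements. The degenerate polynomials $q(ax+by)$ have to be excluded, and Shen \cite{Sh} proved that every other real polynomial satisfies
$$|A+A|\,|f(A,A)|\gtrsim |A|^{5/2}.$$
This determines which polynomials expand on sets with few sums. It leaves open how much they expand, since it gives $|A|^{3/2}$ values at best out of a possible $|A|^2$.

For sets with few \emph{products} the answer is known. Pohoata \cite{Po19} proved quadratic expansion, and Harrison, Mudgal and Schmidt \cite{HMS} obtained it for every one-dimensional algebraic group except the additive group. These proofs rest on unit equations and the Mordell--Lang theorem, which have no additive counterpart. For sets with bounded $K$, near-quadratic bounds were known only for special polynomials, such as $xy$ \cite{ER,Ch} and $x^2+y^2$ \cite{DPS}. Das, Pohoata and Sheffer \cite{DPS}, using the proximity method of Solymosi and Zahl \cite{SZ}, reached the exponent $18/11-\eps$ for polynomials $g(x+p(y))+h(y)$ with $\deg g,\deg h\ge2$.

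In this paper we obtain the optimal exponent for all non-degenerate polynomials. If $A\subset\C$ is finite and $|A+A|\le K|A|$ with $K\ge 3$, then (Theorem \ref{main})
$$|f(A,A)|\ge \exp\big(-C(\log K)^C\big)\,|A|^{2-\eps},\qquad C=C(\deg f,\eps).$$
In particular $|f(A,A)|\ge|A|^{2-o(1)}$ whenever $\log K\le(\log|A|)^{o(1)}$. The $\eps$ cannot be dropped, even for arithmetic progressions, as the multiplication table shows.

The main step is to count points of $A^n$ on an irreducible hypersurface $V\subset\C^n$ of degree $k$. Up to the same factor in $K$, we prove (Theorem \ref{hyper}) that there are at most
$$|A|^{n-2+1/k+\eps}$$
of them, and at most $|A|^{n-2+\eps}$ if $k\ge4$ and $V$ is not covered by linear spaces of codimension one in $V$. For $A=\{1,\dots,N\}$ the first bound is due to Bombieri and Pila \cite{BP,Pi}, and the second is a case of dimension growth \cite{BHS,Sal}. For general $A$, Bays and Breuillard \cite{BB} had an unspecified power saving over the trivial bound $|A|^{n-1}$. The best saving is found in \cite{HMS} for the other one-dimensional groups, and the additive case is left open there.

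We adapt the $p$-adic determinant method of Heath-Brown \cite{HB}. The difficulty is that the elements of a generalized arithmetic progression $G$ may have heights far larger than $|G|$, so that the usual determinants are too big. We use instead a modulus $Q\approx|G|$ modulo which $G$ is almost injective, and form determinants from short vectors of the dual lattice (Theorem \ref{key}). In rank one this estimate is of the kind proved by Konyagin and Steger \cite{KS} and Coppersmith \cite{Co}. The use of Seshadri constants in the determinant method goes back to Salberger. Replacing the generators of $G$ by algebraic numbers is an idea of Chang \cite{Ch}, and the reduction modulo small primes of degree one is as in Koiran \cite{Ko}. Polynomials of low degree need a divisor bound in progressions of growing rank (Theorem \ref{div}), which for bounded rank is due to Chang \cite{Ch}.

The supply of primes of degree one comes from the 2026 preprints quoted in Theorem \ref{qrh}; the generalized Riemann hypothesis would serve equally well. This input is used only in the proof of Theorem \ref{count}. It is not needed for the expansion bound when $\deg f\le3$.

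\section{Algebraic Preliminaries}

We write $X\lesssim Y$ or $X=O(Y)$ if $X\le CY$, where $C$ may depend on degrees, ambient dimensions and the other parameters declared fixed. It never depends on the sets or on the coefficients of polynomials. Heights are absolute logarithmic Weil heights.

\begin{definition}
A polynomial $f\in\C[x,y]$ is \emph{degenerate} if $f=q(ax+by)$ with $q\in\C[t]$. It is \emph{composite} if $f=q(f_1)$ with $f_1\in\C[x,y]$ and $\deg q\ge2$. Its \emph{energy} on $A$ is
$$E_f(A)=|\{(P,P')\in A^2\times A^2: f(P)=f(P')\}|.$$
\end{definition}

Degeneracy means that $f_x$ and $f_y$ are linearly dependent, so for real $f$ this agrees with the notion in \cite{Sh}.

\begin{definition}
A \emph{progression} of rank $r$ is a set $G=\{\theta\cdot v:v\in B\}$, where $\theta\in\C^r$ and $B=\Z^r\cap\prod_i[-X_i,X_i]$ with positive integers $X_i$. Its \emph{volume} is $|B|$, and it is \emph{proper} if $|G|=|B|$. We put $\|v\|=\max_i|v_i|/X_i$.
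\end{definition}

\begin{definition}
Let $g\in\C[x_1,\dots,x_n]$, let $P$ be a zero of $g$, and let $\fm_P$ be the ideal of $P$. We call $P$ \emph{$(e,s)$-regular} if $\nabla g(P)\ne0$ and every polynomial is congruent modulo $(g)+\fm_P^s$ to a polynomial of degree less than $e$.
\end{definition}

The second condition says that the linear map
\begin{equation}\label{matrix}
(F,F')\longmapsto F+F'g \bmod \fm_P^s\qquad(\deg F<e,\ \deg F'<s)
\end{equation}
is onto. Use the monomials as a basis of the source and the products $(x-P)^b$, $|b|<s$, as a basis of the target. The matrix entries are then integer polynomials in $P$ and the coefficients of $g$.

We now list the results that we quote.

\begin{theorem}[Stein \cite{St}]\label{stein}
If $f\in\C[x,y]$ has degree $k\ge1$ and is not composite, then $f-t$ is reducible for fewer than $k$ values $t\in\C$.
\end{theorem}

\begin{theorem}[Sanders \cite{San}]\label{sanders}
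If $A\subset\C$ is finite and $|A+A|\le K|A|$ with $K\ge3$, then $A$ is covered by $\exp(O(\log^7K))$ translates of a proper progression $G$ of rank $O(\log^6K)$ with $|G|\le K^4|A|$.
\end{theorem}

Indeed, \cite[Theorem 1.1]{San} gives such a $G$ in $2A-2A$ with $|G|\ge\exp(-O(\log^7K))|A|$. The covering follows from the Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma, since $G-G$ is covered by $2^r$ translates of $G$.

\begin{theorem}[B\'ezout; Krick, Pardo and Sombra {\cite[Corollary 2.11]{KPS}}]\label{bezout}
Consider a system of integer polynomials in $m$ variables, of degree at most $d$ and with coefficients bounded by $M$. The degrees of the components of its zero set sum to at most $d^m$. Every isolated zero generates a number field of degree at most $d^m$, and its coordinates have height $O(md^m\log(2mM))$.
\end{theorem}

We also use the standard consequence of B\'ezout's theorem that a variety of dimension $j$ and degree $D$ contains at most $D|A|^j$ points of $A^n$.

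\begin{theorem}[Liu \cite{Liu}; Cureton and Thorner \cite{CT}]\label{qrh}
There is an absolute $\delta\in(0,1/2]$ such that for every number field $L$, the function $\zeta_L(s)$ has no zero with $\operatorname{Re}s>1-\delta$. Consequently, for $x\ge2$ the number of prime ideals of $L$ of norm at most $x$ is
$$\operatorname{Li}(x)+O\big(x^{1-\delta}(\log x)^2([L:\Q]+\log|\disc L|)\big).$$
\end{theorem}

The first assertion extends the result of \cite{OAI} to all number fields. The second follows from the explicit formula; see Frei, Sofos and Widmer \cite[Theorem 1.1]{FSW}.

\begin{theorem}[B. Segre; see \cite{Ro}]\label{segre}
Let $X$ be an irreducible projective variety of dimension $m\ge2$. Suppose that the lines of $X$ through a general point form a nonempty family of dimension at least $m-2$. Then $X$ is a quadric or is covered by linear spaces of dimension $m-1$.
\end{theorem}

\begin{theorem}\label{sesh}
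\textup{(a) (Xu \cite[Lemma 1]{Xu}, see also \cite{KSS})} Let $C_t$ be a nonconstant family of irreducible curves on a smooth projective surface, having multiplicity at least $\mu\ge2$ at points $P_t$. Then $C_t^2\ge\mu^2-\mu+1$.

\textup{(b) (Demailly; \cite[Theorem 5.1.17]{Laz})} Let $P$ be a smooth point of an irreducible projective variety $X$. Suppose that $\deg C\ge\kappa_0\operatorname{mult}_PC$ for all irreducible curves $C\subset X$ through $P$, and let $0<\kappa<\kappa_0$. Then for large $j$, the sections of $\mathcal O_X(j)$ surject onto $\mathcal O_{X,P}/\fm_P^{\lceil\kappa j\rceil}$.
\end{theorem}

Finally we need three facts about an $R$-dimensional real normed space. A $\rho$-separated subset of a ball of radius $T$ has at most $(1+2T/\rho)^R$ elements. Hence a lattice has at most $(1+4T)^R$ times as many points in the ball of radius $T$ about $0$ as in the unit ball. By Mahler's transference theorem \cite[Chapter VIII]{Ca}, the successive minima of a lattice $\Lambda$ of full rank and of its dual satisfy $\lambda_1(\Lambda)\lambda_R(\Lambda^*)\le(R!)^2$.

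\section{Main results}

Fix a degree bound $k$, a dimension $n$ and a constant $0<c\le 1/(25(k+1))$. Let $N$ be large in terms of the fixed parameters, and put
$$H=\exp\big((\log N)^{1/10}\big),\qquad \eta=(k+1)c.$$
We write $X\lessapprox Y$ if $X\le N^{o(1)}Y$, uniformly in everything that is not fixed. A progression is \emph{admissible} if it is proper, has rank at most $(\log N)^c$ and has at most $N$ elements.

We begin by replacing complex numbers with algebraic numbers of controlled size.

\begin{lemma}\label{spec}
Let $\theta\in\C^m$ with $m\le(\log N)^{1/20}$. Let $\mathcal P\subset\Z[T_1,\dots,T_m]$ consist of polynomials of degree at most $d=O(1)$, whose number and coefficients are at most $\exp((\log N)^2)$ in absolute value. Then there is $\theta'\in\overline\Q^m$ such that for all $F\in\mathcal P$,
$$F(\theta')=0\iff F(\theta)=0.$$
Moreover, for $L=\Q(\theta')$, the quantities $[L:\Q]$ and $\log|\disc L|$ and the heights of all $\theta_i'$ and $F(\theta')$ are at most $H$.
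\end{lemma}

\begin{proof}
Let $Z$ be the zero set of the members of $\mathcal P$ that vanish at $\theta$. Let $\Psi$ be the product of the other members, and let $U=\{\Psi\ne0\}$. Every point of the nonempty set $Z\cap U$ has the required vanishing pattern.

Suppose $\dim(Z\cap U)>0$. Cutting with general hyperplanes, we find an irreducible curve $\mathcal C\subset Z$ of degree at most $d^m$ that meets $U$. Some coordinate $T_i$ is nonconstant on $\mathcal C$. The smooth projective model of $\mathcal C$ has at most $d^m(1+\deg\Psi)$ points not lying over $\mathcal C\cap U$, so $T_i$ omits at most that many values on $\mathcal C\cap U$. There are also at most $d^m$ values $t$ such that $T_i\equiv t$ on a component of $Z$. Choose an integer $0\le t\le d^m(2+\deg\Psi)$ avoiding both sets, and add the equation $T_i=t$ to those of $Z$. Then $Z\cap U$ stays nonempty and its dimension drops.

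After at most $m$ steps $Z\cap U$ is finite, and we take $\theta'$ in it. This is an isolated zero. By Theorem \ref{bezout}, its degree $D$ and its height are at most $e^{O(m)}(\log N)^{O(1)}$, and the same bound follows for the heights of the $F(\theta')$. Some integer combination $\gamma$ of the $\theta_i'$, with coefficients at most $D^2$, generates $L$. Since $\disc L$ divides the discriminant of the minimal polynomial of $\gamma$ over $\Z$, the same bound holds for $\log|\disc L|$. It is less than $H$.
\end{proof}

When we use this lemma we say that we \emph{specialize}, and we rename $\theta'$ as $\theta$. If $\alpha\in L^*$ has height at most $H$, then
\begin{equation}\label{few}
\sum_\fp|\ord_\fp\alpha|\le3H^2,\qquad \big|\log|\sigma\alpha|\big|\le H^2\quad\text{for all }\sigma:L\to\C.
\end{equation}

The next theorem says that monic congruences of degree $e$ modulo $Q^e$ have hardly more solutions than linear congruences modulo $Q$.

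\begin{theorem}\label{key}
Let $\Lambda$ be a lattice of rank $R\le(\log N)^{1/20}$ in a normed space. Let $S\subset\Lambda$ consist of at most $N^{O(1)}$ vectors of norm at most $2$. Let $m,e,Q$ be positive integers with $m,e,\log Q\le H^{O(1)}$, and let $x_1,\dots,x_m:\Lambda\to\Z$ be linear. Suppose there are real polynomials $F_j$ on $\Lambda$ of degree less than $e$ with
$$x_j(v)^e+F_j(v)\in Q^e\Z\qquad(v\in S,\ 1\le j\le m).$$
Put $\Lambda_Q=\{v\in\Lambda: Q\mid x_j(v)\text{ for all }j\}$, and let $\nu$ be the number of $v\in\Lambda_Q$ with $\|v\|\le1$. Then $|S|\lessapprox\nu$.
\end{theorem}

\begin{proof}
We work in the span of $\Lambda$. Put $T=4(R!)^2$, and let $\nu'$ be the number of $v\in\Lambda_Q$ with $\|v\|\le T$. Then $\nu'\le(1+4T)^R\nu\lessapprox\nu$. By Chebyshev's estimates there is a prime $\ell>\nu'$ with $\ell\nmid Q$ and $\ell\lesssim\nu'+\log Q\lessapprox\nu$.

No nonzero $v\in\Lambda_Q$ with $\|v\|\le T$ lies in $\ell\Lambda$. Otherwise $v/\ell\in\Lambda_Q$, and its multiples would give more than $\nu'$ such vectors. A random homomorphism $\Lambda\to\Z/\ell\Z$ therefore kills each such $v$ with probability $1/\ell$. So there is a linear $x_0:\Lambda\to\Z$ such that
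$$\Lambda'=\{v\in\Lambda_Q:\ell\mid x_0(v)\}$$
has no nonzero vector of norm at most $T$. Split $S$ into $\ell$ classes according to $x_0$ modulo $\ell$. It suffices to show that each nonempty class $S'$ has $|S'|\lessapprox1$.

The dual of $\Lambda'$ is generated by $\Lambda^*$, $x_0/\ell$ and the $x_j/Q$. By transference it contains independent linear forms $\xi_1,\dots,\xi_R$ with $|\xi_i|\le1/2$ on $S$.

Call a homogeneous polynomial of degree $d$ \emph{integral} if it becomes integer-valued on $S'$ after adding a real polynomial of degree less than $d$. Products of integral forms are integral, and so are integer combinations of integral forms of equal degree. The elements of $\Lambda^*$, the form $x_0/\ell$ and the powers $(x_j/Q)^e$ are integral. Put $M=Q^{m(e-1)}$. Expanding a monomial $\xi^a$ in the generators above, and dividing the exponent of each $x_j/Q$ by $e$ with remainder, we see that $M\xi^a$ is integral for every $a$.

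Run through the monomials $\xi^a$ in order of increasing degree, and keep those that are linearly independent of their predecessors as functions on $S'$. We keep exactly $|S'|$ of them, and the square matrix $(M\xi^a(v))_{v,a}$ is nonsingular. Adding to each column a combination of columns of lower degree turns it into an integer matrix. Hence its determinant is a nonzero integer, and Hadamard's inequality gives
$$1\le\prod_a M|S'|^{1/2}2^{-|a|}.$$
So the mean degree of the kept monomials is at most $D=\log_2(M|S'|^{1/2})\le H^{O(1)}$. At least half of them have degree at most $2D$, and therefore
$$|S'|\le2(2D+1)^R\le H^{O(R)}\lessapprox1.\qedhere$$
\end{proof}

\begin{theorem}\label{count}
Fix $e,s\ge1$. Let $G$ be admissible and let $g\in\C[x_1,\dots,x_n]$ have degree at most $k$. Then the number of $(e,s)$-regular zeros of $g$ in $G^n$ is $\lessapprox N^{(n-1)e/s}$.
\end{theorem}

\begin{proof}
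Identify $G^n$ with $B^n\subset\Z^{rn}$. On a positive proportion $S$ of the regular zeros, the same partial derivative, say $\partial g/\partial x_n$, and the same maximal minor of \eqref{matrix} are nonzero. Let $\Delta(P)$ be their product. Specialize $\theta$ and the coefficients of $g$, preserving
$$g(P)=0,\quad \Delta(P)\ne0\quad(P\in S),\qquad \theta\cdot v\ne0\quad(0\ne v\in B).$$

\emph{Choice of primes.} Put $Y=\exp((\log N)^{1/2})$. By Theorem \ref{qrh}, the field $L$ has at least $Y/(2\log Y)$ prime ideals with norm in $(Y,2Y]$. At most $H\sqrt{2Y}+2H^2$ of them are ramified or have residue degree above one, and at most $H$ lie over any rational prime. So at least $Y^{1/2}$ primes $p\in(Y,2Y]$ admit an embedding $L\subset\Q_p$, and we fix one for each. Discard $p$ if some $\theta_i$ or some coefficient of $g$ is not in $\Z_p$. Discard it also if $\Delta(P)$ is a nonunit for more than $Y^{-1/4}|S|$ points $P\in S$. By \eqref{few}, at least $Y^{1/3}$ primes remain.

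\emph{Choice of modulus.} We construct lattices $\Z^r=\Lambda_0\supset\Lambda_1\supset\cdots$, and write $\nu_j=|\Lambda_j\cap B|$. Suppose $\Lambda_j$ contains a nonzero $v$ with $\|v\|\le(2Y)^{-s}$. By \eqref{few} we can choose a remaining prime $p=p_{j+1}$, not used before, at which $\theta\cdot v$ is a unit. Put
$$\Lambda_{j+1}=\{w\in\Lambda_j:\theta\cdot w\in p^s\Z_p\}.$$
The sets $iv+(\Lambda_{j+1}\cap B)$ with $0\le i<p^s$ are disjoint, and they consist of vectors of $\Lambda_j$ of norm at most $2$. Hence $p^s\nu_{j+1}\le9^r\nu_j$. Since $1\le\nu_j\le N$ and $p^s/9^r\ge Y^{1/2}$, the process stops after $t\le2\sqrt{\log N}$ steps, long before the primes run out. With $Q=(p_1\cdots p_t)^s$ we have
$$Q\le9^{rt}N\lessapprox N,\qquad \nu_t\le\big(1+2(2Y)^s\big)^r\lessapprox1.$$
After deleting at most half of $S$, we may assume that $\Delta(P)$ is a unit at every $p_j$ for all $P\in S$.

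\emph{Residue classes.} Let $p$ be one of the $p_j$. Given the first $n-1$ coordinates of $P\in S$ modulo $p^e$, Hensel's lemma leaves at most $k$ possibilities for the last. So $S$ splits into at most
$$k^t(p_1\cdots p_t)^{e(n-1)}\lessapprox N^{(n-1)e/s}$$
classes, within each of which all points are congruent modulo every $p_j^e$.

Let $S'$ be a class and let $P\in S'$. The map \eqref{matrix} is onto over $\Z_p$, because one of its maximal minors is a unit. So for each $i$ there is $F_i\in\Z_p[x_1,\dots,x_n]$ of degree less than $e$ with $x_i^e+F_i\in(g)+\fm_P^s$ in $\Z_p[x_1,\dots,x_n]$. Thus $x_i^e+F_i\equiv0\pmod{p^{es}}$ on $S'$. By the Chinese remainder theorem, we can replace $\theta$ and the coefficients of the $F_i$ by integers congruent to them modulo every $p_j^{es}$. The coordinates $x_i$ become integer linear forms on $\Z^{rn}$, and $x_i^e+F_i\equiv0\pmod{Q^e}$ on $S'$. Theorem \ref{key} applies with $\Lambda_Q=\Lambda_t^n$, and gives $|S'|\lessapprox\nu_t^n\lessapprox1$.
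\end{proof}

To use this theorem we need to know that most points are regular.

\begin{lemma}\label{regular}
\textup{(a)} Every smooth point of an irreducible curve of degree $k$ in $\C^2$ is $(e,\,k(e-1)-k^2)$-regular for all $e\ge k+2$.

\textup{(b)} Let $k\ge4$ and $0<\kappa<2$. There is a finite set of pairs $(e,s)$ with $s\ge\kappa e$ that has the following property. If an irreducible surface of degree $k$ in $\C^3$ is not covered by lines, then for one of these pairs all its points outside a curve of degree $O(1)$ are $(e,s)$-regular.
\end{lemma}

\begin{proof}
Let $X$ be the projective closure. As $X$ is a hypersurface, the sections of $\mathcal O_X(e-1)$ are the restrictions of polynomials of degree less than $e$.

(a) The dualizing sheaf of $X$ has degree $k(k-3)$. For $s=k(e-1)-k^2$, the line bundle $\mathcal O_X(e-1)(-sP)$ has the larger degree $k^2$. So its $H^1$ vanishes, which is the required surjectivity.

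(b) We claim that a very general $P\in X$ satisfies $\deg C\ge2\operatorname{mult}_PC$ for all irreducible curves $C$ through it. Suppose not. Pointed curves form countably many families, so on a resolution of $X$ there is a family of pointed curves whose points fill a dense set, with multiplicity $\mu$ and degree $d\le2\mu-1$. If $\mu=1$ these curves are lines, and then lines cover $X$. If $\mu\ge2$, the Hodge index theorem and Theorem \ref{sesh}(a) give
$$d^2\ge kC^2\ge4(\mu^2-\mu+1)>(2\mu-1)^2.$$
Both are contradictions, so the claim holds. By Theorem \ref{sesh}(b), the surface has an $(e,s)$-regular point for some pair with $s\ge\kappa e$.

The equations of the surfaces in question form a constructible set, as do the equations having an $(e,s)$-regular zero. A constructible set over $\C$ covered by countably many constructible sets is covered by finitely many of them. So finitely many pairs suffice. Finally, given one regular point, choose a partial derivative and a maximal minor of \eqref{matrix} that are nonzero there. Their product has bounded degree, and every point of the surface where it is nonzero is regular.
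\end{proof}

\begin{theorem}\label{hyper}
Let $V\subset\C^n$, $n\ge2$, be an irreducible hypersurface of degree $k\ge2$. Put $\alpha=n-2$ if $n\ge3$, $k\ge4$ and $V$ is not covered by affine subspaces of dimension $n-2$ contained in $V$. Otherwise put $\alpha=n-2+1/k$. For every $\eps>0$ there is $C=C(n,k,\eps)$ such that every finite $A\subset\C$ with $|A+A|\le K|A|$, $K\ge3$, satisfies
$$|V\cap A^n|\le\exp\big(C(\log K)^C\big)|A|^{\alpha+\eps}.$$
\end{theorem}

\begin{proof}
We first show that for admissible $G$,
\begin{equation}\label{forG}
|V\cap G^n|\lessapprox N^{\alpha+\eps}.
\end{equation}
A plane curve has $O(1)$ singular points, so for $n=2$ this follows from Theorem \ref{count} and Lemma \ref{regular}(a) with $e$ large. For $n=3$ and $\alpha=1$ it follows from Theorem \ref{count} and Lemma \ref{regular}(b) with $\kappa=2/(1+\eps)$, since the exceptional curve contains $O(N)$ points of $G^3$.

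In general we slice, as in \cite{Pi,BHS}. Put $j=3$ if $\alpha=n-2$, and $j=2$ otherwise, and assume $n>j$. Call an affine $j$-space \emph{good} if it meets $V$ in an irreducible hypersurface of degree $k$ which, when $j=3$, is not covered by lines. A general $j$-space is good. Indeed, Bertini's theorem gives irreducibility. When $j=3$, Theorem \ref{segre} shows that the directions of the lines of $V$ through a general point $P$ form a subset of $\mathbb P^{n-1}$ of dimension at most $n-4$. So a general $3$-space through $P$ contains none of these lines.

For an $n\times n$ matrix $M$ and $y\in\C^{n-j}$, let $W_{M,y}$ be the set of $x$ such that $Mx$ has last $n-j$ coordinates $y$. Goodness is a constructible condition on $(V,M,y)$. Hence there is a nonzero polynomial $\Psi(M,y)$ of degree $O(1)$, outside whose zeros $M$ is invertible and $W_{M,y}$ is good. Choose an integer matrix $M$ with entries $O(1)$ and $\Psi(M,\cdot)\not\equiv0$. The set $M(G^n)$ is covered by $e^{O(r)}\lessapprox1$ translates of $G^n$, so it suffices to count the points of $MV$ in one translate. There are at most $N^{n-j}$ values of $y$. Each good one contributes $\lessapprox N^{1/k+\eps}$ points if $j=2$, and $\lessapprox N^{1+\eps}$ points if $j=3$. The points with $\Psi(M,y)=0$ lie on a proper subvariety of $MV$ of bounded degree, and number $O(N^{n-2})$. This proves \eqref{forG}.

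Now take $G$ from Theorem \ref{sanders} and put $N=K^4|A|$. If $N$ is bounded, or if $\log K>(\log N)^{c/7}$, the theorem follows from the bound $|A|^n\le N^n$ with $C$ large. Otherwise $G$ is admissible. We cover $A^n$ by $\exp(O(\log^7K))$ translates of $G^n$ and apply \eqref{forG}, with $\eps/2$, to the corresponding translates of $V$.
\end{proof}

The remaining ingredient is a divisor bound. Its two progressions need not be proper, and the second may be much larger than $N$.

\begin{theorem}\label{div}
Let $G_1,G_2$ be progressions of rank at most $(\log N)^\eta$, with volumes at most $N^3$ and $\exp((\log N)^{1+\eta})$ respectively. For every $\gamma\ne0$, there are at most $N^{13\eta}$ elements $u\in G_1$ with $\gamma/u\in G_2$.
\end{theorem}

\begin{proof}
Let $S$ be the set of such $u$. Fix coordinate vectors $v_1(u)\in B_1$ of $u$ and $v_2(u)\in B_2$ of $\gamma/u$. Specialize $\gamma$ and the generators of $G_1$ and $G_2$, preserving the equations $u\cdot(\gamma/u)=\gamma$ and keeping $\gamma$, the elements of $S$ and their differences nonzero. Put $\Gamma=(\log N)^{1/4}$.

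\emph{Large primes.} Let $G_i$ have rank $r_i$ and sides $X_{ij}$. Give $\R^{r_i}$ the Euclidean norm $|v|^2=\sum_jv_j^2/(r_i\Gamma^2X_{ij}^2)$, so that $|v|\le1/\Gamma$ on $B_i$. For nonempty $S'\subset S$, let $D_i(S')$ be the covolume, in its span, of the lattice generated by the $v_i(u)$ with $u\in S'$. The Cauchy--Binet formula and Hadamard's inequality give
$$|B_i|^{-1}(r_i\Gamma)^{-r_i}\le D_i(S')\le1.$$
Adjoining one more vector of $B_i$ to a lattice either divides the covolume by an index, or raises the rank and multiplies the covolume by at most $1/\Gamma$. So $D_i$ does not decrease on passing to subsets.

Suppose that $\ord_\fp$ is not constant on $S'$, for some $\fp$ above a prime $p>\Gamma$. Split $S'$ into the set $S^-$ where $\ord_\fp$ is minimal, and the rest $S^+$. Let $u_0\in S^-$. If $j\,v_1(u_0)$ lies in the lattice generated by $v_1(S^+)$, then $\ord_\fp(ju_0)>\ord_\fp(u_0)$, and so $p\mid j$. Thus adjoining $v_1(u_0)$ raises the rank or gives index at least $p$. Hence $D_1(S^+)\ge\Gamma D_1(S')$. The same argument for $\gamma/u$ gives $D_2(S^-)\ge\Gamma D_2(S')$.

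Starting from $S$, split in this way for as long as possible. Each branch of the resulting binary tree has at most $a$ steps of type $+$ and at most $b$ steps of type $-$, where
$$a=(3+o(1))\frac{\log N}{\log\Gamma},\qquad b=(1+o(1))\frac{(\log N)^{1+\eta}}{\log\Gamma}.$$
So the number of leaves is at most
$$\binom{a+b}{a}\le\exp\big(a+a\log(1+b/a)\big)=N^{12\eta+o(1)}.$$
The quotient of two elements of the same leaf is a unit at all primes above $\Gamma$.

\emph{Small primes and infinity.} Let $U\subset L$ be the $\Q$-span of $G_1$, of dimension $\rho\le r_1$. Let $\ell$ be $\infty$ or a prime at most $\Gamma$. The embeddings $\sigma:L\to\overline{\Q}_\ell$ span the space of $\overline{\Q}_\ell$-valued linear forms on $U$. For $u\in S$, choose $\sigma_1,\dots,\sigma_\rho$ that maximize the absolute value of the determinant of the forms $\sigma_i/\sigma_i(u)$. By Cramer's rule, every $\sigma$ satisfies
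$$\frac{\sigma}{\sigma(u)}=\sum_i c_i\frac{\sigma_i}{\sigma_i(u)}\ \text{ on }U,\qquad|c_i|_\ell\le1.$$
For each $\ell$, record the $\sigma_i$ and the values $|\sigma_i(u)|_\ell$, exactly if $\ell$ is finite and up to a factor $2$ if $\ell=\infty$. By \eqref{few} there are at most $H^{O(r_1\Gamma)}\lessapprox1$ records.

If $u$ and $u'$ have the same record, then $|\sigma(u'/u)|_\ell\le1$ for finite $\ell$, and $|\sigma(u'/u)|_\infty\le2r_1$. If they also lie in the same leaf, then $u'/u$ is an algebraic integer in $u^{-1}U$. Distinct algebraic integers are $1$-separated in the norm $\max_\sigma|\sigma(\cdot)|_\infty$. So given $u$, there are at most $(1+4r_1)^{r_1}\lessapprox1$ such $u'$. Altogether $|S|\le N^{12\eta+o(1)}$.
\end{proof}

\begin{remark}\label{values}
Let $G$ be admissible of rank $r$. The values of an affine function on $G^2$ or $(G-G)^2$ lie in a progression that can serve as $G_1$. The values on $G^4$ of a polynomial of degree at most $k$ lie in a progression of rank at most $(4r+1)^k$ with sides at most $N^k$, which can serve as $G_2$. To see this, expand the function in the coordinates of $B^4$ and use its coefficients as generators.
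\end{remark}

\begin{theorem}\label{main}
For every $k$ and $\eps>0$ there is $C$ with the following property. Let $f\in\C[x,y]$ be non-degenerate of degree $k$, and let $A\subset\C$ be finite with $|A+A|\le K|A|$, $K\ge3$. Then
$$E_f(A)\le\exp\big(C(\log K)^C\big)|A|^{2+\eps},$$
and consequently
$$|f(A,A)|\ge\exp\big(-C(\log K)^C\big)|A|^{2-\eps}.$$
\end{theorem}

We make some reductions before the proof. The second inequality follows from the first, because $|f(A,A)|\,E_f(A)\ge|A|^4$ by Cauchy--Schwarz. If $f=q(f_1)$, then $E_f\le(\deg q)E_{f_1}$. So we may assume that $f$ is not composite and $k\ge2$. Next, $E_f(A)^{1/2}$ is the $\ell^2$ norm of the function $t\mapsto|\{P\in A^2:f(P)=t\}|$. By the triangle inequality and the last paragraph of the proof of Theorem \ref{hyper}, it is enough to show that
\begin{equation}\label{goal}
E_f(G)\lessapprox N^{2+13\eta}
\end{equation}
for all admissible $G$ and all such $f$, and then to take $c$ small in terms of $\eps$ and $k$.

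\begin{proof}
\emph{Case 1: $f$ is constant on some line.} Write $f-t_0=\lambda\psi$ with $\lambda$ of degree one. By Theorem \ref{stein}, fewer than $k$ level curves are reducible, and they contribute $O(N^2)$ to the energy. On any other level curve $f=t$ we have $\lambda\psi=t-t_0\ne0$. By Theorem \ref{div} and Remark \ref{values}, the function $\lambda$ takes at most $N^{13\eta}$ values on the points of $G^2$ on this curve. Each value is taken at most $k$ times, and \eqref{goal} follows.

From now on we assume that $f$ is constant on no line.

\smallskip
\emph{Case 2: $k\ge4$.} Let $V\subset\C^4$ be given by $f(P)=f(P')$. The fibres of $f(P):V\to\C$ have dimension two, and all but finitely many are irreducible by Theorem \ref{stein}. So $V$ is irreducible. It has degree $k$, since the gradient of its equation is generically nonzero on it. By \eqref{forG} with $\eps=\eta$, it suffices to show that $V$ is not covered by planes.

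Let $\{(P+\alpha t,P'+\beta t):t\in\C^2\}$ be a plane in $V$, with $\alpha,\beta$ linear maps. If $\alpha t=0$ for some $t\ne0$, then $f$ is constant on the line $P'+\C\beta t$, which is excluded. So $\alpha$ is invertible, and so is $\beta$. The plane is therefore the graph of an invertible affine map preserving $f$. If planes covered $V$, these maps would form an infinite algebraic group, which would contain a copy of $\mathbb G_m$ or $\mathbb G_a$. A copy of $\mathbb G_m$ is diagonal in suitable affine coordinates, so it has a dense orbit in a coordinate axis, and $f$ is constant on that axis. A copy of $\mathbb G_a$ is unipotent, so its general orbit is a line or a conic. Such an orbit cannot lie in an irreducible level curve of degree $k\ge4$. Both are contradictions.

\smallskip
In the remaining cases $k\le3$. For $h\in(G-G)^2$, put
$$S_h=\{P\in G^2:f(P+h)=f(P)\},\qquad\text{so that}\quad E_f(G)\le\sum_h|S_h|.$$
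For $h\ne0$ the polynomial $f(P+h)-f(P)$ is nonzero, since otherwise $f$ would be constant on lines parallel to $h$. So $|S_h|\lesssim N$ for $h\neq0$. As $|G-G|\le2^rN\lessapprox N$, the $h$ on any curve of bounded degree, together with $h=0$, contribute $\lessapprox N^2$. We may ignore them. Let $f_k$ be the top homogeneous part of $f$.

\smallskip
\emph{Case 3: $k=3$ and $f_3$ is not a cube.} With $Z=P+h/2$ we have
$$f(P+h)-f(P)=h\cdot\nabla f(Z)+\tfrac14f_3(h).$$
Regard this as a conic in $Z$. The determinant $D(h)$ of its quadratic part is a nonzero multiple of the Hessian of $f_3$, which does not vanish identically. The determinant of the whole conic is a cubic form in $h$ plus $\frac14f_3(h)D(h)$. The last term has degree five, so this determinant does not vanish identically either. For $h$ outside a curve of bounded degree, the equation of $S_h$ thus reads $\lambda_1(P)\lambda_2(P)=\gamma$, where $\gamma\ne0$ and the $\lambda_i$ are affine functions with independent linear parts. Theorem \ref{div} gives $|S_h|\le N^{13\eta}$, and \eqref{goal} follows.

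\smallskip
If $k=2$ and $f_2$ is not a square, then $f$ is constant on a line. So we are left with the case that $f_k$ is a power of a linear form. Write $P=(P_1,P_2)$. After possibly exchanging $P_1$ and $P_2$, there are coordinates $x=P_1+\mu P_2$ and $y=P_2$ in which
$$f=g(x)+y(ax+by+b'),\qquad\deg g=k,$$
with $a=b=0$ if $k=2$. If $b=0$ and $a\ne0$, then $f$ is constant on the line $ax+b'=0$. So either $a=b=0$ or $b\ne0$. Put $u=x(h)$ and $w=y(h)\in G-G$. These determine $h$, and we may assume $uw\ne0$.

\smallskip
\emph{Case 4: $a=b=0$.} Here $b'\ne0$, and the equation is
$$u\cdot\frac{g(x+u)-g(x)}{u}=-b'w.$$
The second factor is a polynomial in $(P,P+h)$. By Theorem \ref{div} and Remark \ref{values}, each $w$ allows at most $N^{13\eta}$ values of $u$ in solutions with $(P,P+h)\in G^4$. Given $u$ and $w$, there are at most $k-1$ values of $x$ and at most $N$ values of $y$. This proves \eqref{goal}.

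\smallskip
\emph{Case 5: $k=3$ and $b\ne0$.} Let $g_3$ be the leading coefficient of $g$. Identify $G^2$ with $B^2$, so that $x$ and $y$ become complex linear forms on $\Z^{2r}$. Suppose $S_h$ is nonempty, fix $v_0\in S_h$ and put $S=S_h-v_0$. The equation of $S_h$ has the form $3g_3ux^2+(\cdots)x+(au+2bw)y+(\cdots)=0$. Hence for some $\alpha\in\C$,
\begin{equation}\label{parabola}
x(v)^2=\alpha x(v)+\beta y(v)\quad(v\in S),\qquad\beta=-\frac{au+2bw}{3g_3u}.
\end{equation}
Let $\Lambda$ be the lattice generated by $S$, and let $\nu_h$ be the number of $v\in\Lambda\cap B^2$ with $x(v)=0$. We claim that
\begin{equation}\label{nuh}
|S_h|\lessapprox\nu_h.
\end{equation}

For the proof of this claim only, specialize $\theta,\mu,\alpha,\beta$. We preserve the equations $x(v)^2=\alpha x(v)+\beta y(v)$ on $S$, and the vanishing or nonvanishing of $x(v)$ for each $v\in B^2$. Multiply $x$ by a positive integer at most $\exp(H^{O(1)})$ so that it takes values in the ring of integers of $L$. Let $x_1,\dots,x_d:\Lambda\to\Z$ be its coordinates in an integral basis, where $d=[L:\Q]$. Each $x_j$ is a complex linear combination of the $d$ conjugate forms $x^\sigma$, and each $(x^\sigma)^2$ agrees on $S$ with a linear form. Every monomial of degree $d+1$ in the $x^\sigma$ is divisible by some $(x^\sigma)^2$. So $x_j^{d+1}$ agrees on $S$ with a polynomial of degree at most $d$, which we may replace by its real part. The hypothesis of Theorem \ref{key} therefore holds with $e=d+1$ and any $Q$. Take $Q$ larger than all $|N_{L/\Q}(x(v))|$ with $v\in B^2$; by \eqref{few} we can have $\log Q\le H^{O(1)}$. A vector $v\in\Lambda\cap B^2$ then lies in $\Lambda_Q$ exactly when $x(v)=0$. This proves \eqref{nuh}.

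It remains to bound $\sum_h\nu_h$. Let $v\ne0$ be counted by $\nu_h$. Since $G$ is proper, $z=y(v)$ is a nonzero element of $G$ that determines $v$. We can write
$$v=\sum_ic_iv_i,\qquad v_i\in S,\quad c_i\in\Z,\quad\sum_i|c_i|\le N^{O(r)}.$$
Indeed, a maximal independent subset of $S$ generates a sublattice of index $J\le N^{O(r)}$ in $\Lambda$. The coset of $v$ contains a sum of at most $J$ elements of $S$, and Cramer's rule bounds the coefficients of the difference.

Put $\zeta=\sum_ic_ix(v_i)^2$. By \eqref{parabola} we have $\zeta=\beta z$, that is,
$$u\,(3g_3\zeta+az)=-2bwz\ne0.$$
The factor $3g_3\zeta+az$ lies in a progression that does not depend on $h$. Its generators are the $a\theta_i$ and $3g_3$ times the products of two coefficients of the form $x$. It has rank $O(r^2)$ and sides $N^{O(r)}$, so it can serve as $G_2$ in Theorem \ref{div}, as $\eta\ge4c$. Hence each pair $(w,z)$ allows at most $N^{13\eta}$ values of $u$. Summing over the $h$ under consideration, we obtain
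$$\sum_h\nu_h\le|G-G|^2+|G-G|\,|G|\,N^{13\eta}\lessapprox N^{2+13\eta}.$$
Together with \eqref{nuh}, this gives \eqref{goal} and completes the proof.
\end{proof}

\begin{remark}
The exponents in Theorem \ref{hyper} cannot be lowered. Take $A=\{-N,\dots,N\}$, and take $V$ to be $x_2=x_1^k$, or a hypersurface containing a coordinate subspace of dimension $n-2$.
\end{remark}

\begin{remark}
We have not proved a polynomial dependence on $K$. When $K$ is a fixed power of $|A|$, our bounds are trivial and the incidence bounds of \cite{Sh,DPS} are stronger. Some loss in that range is unavoidable. For every $\delta'>0$, Pohoata \cite{Po26} constructs sets with $K\le|A|^{\delta'}$ on which $x+y+(x-y)^2$ takes at most $|A|^{2-c'}$ values, where $c'=c'(\delta')>0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} M. Bays and E. Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

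\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem{BHS} T. D. Browning, D. R. Heath-Brown and P. Salberger, \emph{Counting rational points on algebraic varieties}, Duke Math. J. 132 (2006).

\bibitem{Ca} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{Ch} M.-C. Chang, \emph{Factorization in generalized arithmetic progressions and application to the Erd\H os--Szemer\'edi sum-product problems}, Geom. Funct. Anal. 13 (2003).

\bibitem{Co} D. Coppersmith, \emph{Small solutions to polynomial equations, and low exponent RSA vulnerabilities}, J. Cryptology 10 (1997).

\bibitem{CT} Cureton and Thorner, preprint (2026), Theorem 1.1, as quoted in arXiv:2610.37179, Section 3.1.

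\bibitem{DPS} S. Das, C. Pohoata and A. Sheffer, \emph{Expanding polynomials for sets with additive structure}, arXiv:2410.20618.

\bibitem{ER} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003).

\bibitem{ES} P. Erd\H os and E. Szemer\'edi, \emph{On sums and products of integers}, Studies in Pure Mathematics, Birkh\"auser, 1983.

\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{HMS} J. Harrison, A. Mudgal and H. Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem{KSS} A. L. Knutsen, W. Syzdek and T. Szemberg, \emph{Moving curves and Seshadri constants}, Math. Res. Lett. 16 (2009).

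\bibitem{Ko} P. Koiran, \emph{Hilbert's Nullstellensatz is in the polynomial hierarchy}, J. Complexity 12 (1996).

\bibitem{KS} S. V. Konyagin and T. Steger, \emph{On polynomial congruences}, Math. Notes 55 (1994).

\bibitem{KPS} T. Krick, L. M. Pardo and M. Sombra, \emph{Sharp estimates for the arithmetic Nullstellensatz}, Duke Math. J. 109 (2001).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\operatorname{Re}s>7/8$}, preprint, September 2026.

\bibitem{Pi} J. Pila, \emph{Density of integral and rational points on varieties}, Ast\'erisque 228 (1995).

\bibitem{Po19} C. Pohoata, \emph{Expanding polynomials on sets with few products}, arXiv:1905.03456.

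\bibitem{Po26} C. Pohoata, \emph{Split primes and the Elekes--R\'onyai problem}, arXiv:2606.13619.

\bibitem{Ro} E. Rogora, \emph{Varieties with many lines}, Manuscripta Math. 82 (1994).

\bibitem{Sal} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. 126 (2023).

\bibitem{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012).

\bibitem{Sh} C.-Y. Shen, \emph{Algebraic methods in sum-product phenomena}, arXiv:0911.2627.

\bibitem{SZ} J. Solymosi and J. Zahl, \emph{Improved Elekes--Szab\'o type estimates using proximity}, J. Combin. Theory Ser. A 201 (2024).

\bibitem{St} Y. Stein, \emph{The total reducibility order of a polynomial in two variables}, Israel J. Math. 68 (1989).

\bibitem{Vu} V. Vu, \emph{Sum-product estimates via directed expanders}, Math. Res. Lett. 15 (2008).

\bibitem{Xu} G. Xu, \emph{Ample line bundles on smooth surfaces}, J. Reine Angew. Math. 469 (1995).

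\end{thebibliography}

\end{document}
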